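\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\XG}{X_\Gamma}
\newcommand{\cc}{\mathfrak c}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\dist}{dist}

\title{Ergodic integrals and rational ergodicity for $\Z^d$-extensions of translation flows beyond bounded type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study translation flows on $\Z^d$-covers whose homogeneous automorphisms form a lattice. The flow is ergodic in every non-periodic direction. In almost every direction we find the asymptotics of its ergodic integrals. We also prove a dichotomy: either the flow is boundedly rationally ergodic in every non-periodic direction, or it fails to be weakly rationally ergodic in almost every direction. In particular, the deterministic random walk of Aaronson and Keane is boundedly rationally ergodic for every irrational rotation number, with an explicit return sequence.
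\\[2mm] {\it Mathematics Subject Classification.} Primary 37E35, Secondary 37A40, 11K38, 60F05.
\\[1mm] {\it Keywords and phrases.} translation flow, $\Z^d$-cover, Veech dichotomy, local limit theorem, rational ergodicity.
\end{abstract}

\section{Introduction}

Let $\phi_t$ be a conservative ergodic flow preserving an infinite measure $m$, and write $S_TG=\int_0^TG\circ\phi_t\,dt$. By Hopf's theorem, the ergodic integrals of any two positive integrable functions are asymptotically proportional. By Aaronson's theorem, no deterministic normalization gives them a positive finite limit almost everywhere \cite{Aa}. What one can hope for is a formula
\begin{equation}\label{eq:goal}
S_TG(x)=a(T)\Big(\Phi_T(x)\int G\,dm+o(1)\Big),
\end{equation}
where $\Phi_T$ does not depend on $G$ and has a limit law.

A related question is whether the mean $a_T(F)=\int_FS_T\one_F\,dm$ reflects the typical size of $S_T\one_F$. The flow is \emph{weakly rationally ergodic} if there is a set $F$ of positive finite measure such that
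\[
\frac1{a_T(F)}\int_AS_T\one_B\,dm\longrightarrow\frac{m(A)m(B)}{m(F)^2}\qquad\text{for all measurable }A,B\subset F.
\]
It is \emph{boundedly rationally ergodic} if $\|S_T\one_F\|_\infty\le Ca_T(F)$ for some $F$ of positive finite measure and all $T\ge1$. The second property implies rational ergodicity, which implies the first \cite{Aa,Aa79}.

We consider these questions for the translation flow on a $\Z^d$-cover $\XG$ of a compact translation surface $X$. The basic example is the infinite staircase. Its Poincar\'e map is the \emph{deterministic random walk}
\begin{equation}\label{eq:skew}
(x,n)\mapsto(x+\alpha,\,n+\varphi(x))\quad\text{on }\R/\Z\times\Z,\qquad\varphi=\one_{[0,1/2)}-\one_{[1/2,1)},
\end{equation}
which is ergodic for all irrational $\alpha$ \cite{CK}. For quadratic $\alpha$, Aaronson and Keane \cite{AK} proved rational ergodicity in 1982, and Avila, Dolgopyat, Duryev and Sarig \cite{ADDS} proved \eqref{eq:goal} with $a(T)=T/\sqrt{\log T}$. For $\alpha$ of bounded type, bounded rational ergodicity is due to Aaronson, Bromberg and Nakada \cite{ABN}, and a local limit theorem was recently obtained by Dolgopyat and Sarig \cite{DS26}. Other step functions over quadratic rotations are treated in \cite{ABC}. On surfaces of higher genus, Bruin, Fougeron, Ravotti and Terhesiu \cite{BFRT} gave expansions refining \eqref{eq:goal} in the stable direction of a pseudo-Anosov map that commutes with the deck group; see also \cite{ACRT}. That paper is our starting point.

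In all these results on ergodic integrals the Teichm\"uller geodesic is bounded, so they concern a set of directions of measure zero. Here we remove this restriction. Some hypothesis on the cover is needed, since there are covers on which almost no direction is ergodic \cite{FU}. We call $\XG$ a \emph{lattice cover} if the affine automorphisms commuting with the deck group form a lattice in $\SL_2(\R)$. For lattice covers with $d=1$ that contain an infinite strip, Hubert and Weiss \cite{HuW} proved ergodicity outside a set of directions of Hausdorff dimension less than one. For other ergodicity results based on affine symmetries, see \cite{Ho}.

In a periodic direction, $X$ is a union of cylinders. The core curve of each cylinder determines a deck transformation $v\in\Z^d$, its \emph{drift}. We call the direction \emph{balanced} if its drifts are all zero, or are all non-zero and parallel. Let $r$ be the dimension of the space spanned by the drifts in all periodic directions. Our main result is the following; precise versions are in Section~\ref{sec:main}.

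\begin{thm}\label{thm:intro}
Let $\XG$ be a lattice $\Z^d$-cover, $d\ge1$.
\begin{itemize}
\item[(a)] The flow on $\XG$ is ergodic in every direction that is not periodic on $X$.
\item[(b)] Let $a(T)=T/(\log T)^{(d+r)/2}$. In almost every direction, \eqref{eq:goal} holds for all $G\in C_c^1(\XG)$ and all $T$ outside a set of logarithmic density zero, with error $O((\log T)^{-\delta})$ uniformly in $x$. If the direction and the point are random, $S_TG/a(T)$ converges in distribution to $Y\int G\,dm$, where $Y>0$ is an explicit random variable.
\item[(c)] If all periodic directions are balanced, the flow is boundedly rationally ergodic in every non-periodic direction. Otherwise, in almost every direction, it is not weakly rationally ergodic.
\end{itemize}
\end{thm}

Part (a) is a Veech dichotomy for infinite abelian covers. Parts (b) and (c) are new already for rotations.

\begin{corollary}\label{cor:walk}
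Let $\alpha\in(0,1)$ be irrational, with continued fraction denominators $q_j$. Let $\mathcal V_n(\alpha,x)$ be the number of visits to level $0$ in the first $n$ steps of the orbit of $(x,0)$ under \eqref{eq:skew}.
\begin{itemize}
\item[(a)] The map \eqref{eq:skew} is boundedly rationally ergodic for every irrational $\alpha$. With absolute implied constants,
\[
\|\mathcal V_n(\alpha,\cdot)\|_\infty\asymp\int_0^1\mathcal V_n(\alpha,x)\,dx\asymp n\Bigg(\sum_{q_j\le n,\ q_j\text{ odd}}\frac{\min(q_{j+1},n)^2}{q_j^2}\Bigg)^{-1/2}.
\]
\item[(b)] If $(\alpha,x)$ is uniform in $[0,1]^2$, then $\frac{\log n}n\mathcal V_n$ converges in distribution to $p(Z)$. Here $Z=\sum_jU_j/s_j$, the $U_j$ are independent and uniform in $[-\frac12,\frac12]$, $(s_j)$ is an independent Poisson process on $(0,\infty)$ of intensity $4/\pi^2$, and $p$ is the conditional density of $Z$ given $(s_j)$.
\item[(c)] If $\varphi$ is replaced by $\one_{[0,1/3)}-\one_{[1/3,2/3)}$, the map is ergodic for all irrational $\alpha$, but for almost every $\alpha$ it is not weakly rationally ergodic.
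\end{itemize}
\end{corollary}

By \cite{ABC}, the map in (c) is boundedly rationally ergodic for quadratic $\alpha$. So self-similar directions do not always predict the typical behaviour.

Several ideas below have precedents. Renormalization by homogeneous automorphisms and Fourier inversion over the deck group are used in \cite{ADDS,BFRT}. The normalization in Theorem~\ref{thm:intro}(b) is the one found by Ledrappier and Sarig \cite{LS} for horocycle flows on covers of surfaces with cusps. There the local density is a fixed stable density, whereas ours is random. The Poisson process of large partial quotients underlies Kesten's Cauchy law \cite{Ke,DF}, and it appears in the non-local temporal limit theorems of \cite{DS20}. Bounds for twisted integrals that gain a factor at each return to a compact set occur in \cite{BS,Fo}. Our main tool is a bound of this kind, Proposition~\ref{prop:twist}, which is uniform over cusp excursions of any length. Its proof uses the spectral theorem for the flow and a Poincar\'e inequality in place of transfer operators.

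Section~\ref{sec:covers} sets up the renormalization and gives examples. Section~\ref{sec:limit} states and proves the main results. The statistics of cusp excursions are worked out in the Appendix.

\section{Abelian covers and their renormalization}\label{sec:covers}

\subsection{Groups of homogeneous automorphisms}

Let $X$ be a compact translation surface of area one, and let $\Sigma\neq\emptyset$ be a finite set containing its cone points. Let $\XG$ be a connected regular cover of $X\setminus\Sigma$ with deck group $\{\Delta_n\}_{n\in\Z^d}$. We write $m$ for the area on both surfaces, and we identify deck-invariant functions with functions on $X$. An orientation preserving affine automorphism of $(X,\Sigma)$ is \emph{homogeneous} if it has a lift that commutes with all $\Delta_n$. We use one letter for the automorphism, its derivative and a chosen lift. The standing assumptions are:
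\begin{itemize}
\item[(H1)] $\Lambda$ is an infinite, finitely generated, torsion-free group of homogeneous automorphisms.
\item[(H2)] The direction $\theta$ of the unit speed flow $\phi_t$ is in the limit set of $\Lambda$, and is not fixed by a parabolic element of $\Lambda$.
\end{itemize}
Torsion can always be removed by passing to a subgroup of finite index. The derivative identifies $\Lambda$ with a discrete subgroup of $\SL_2(\R)$. If $\Lambda$ is a lattice, (H2) says exactly that $\theta$ is not a periodic direction of $X$ \cite{Ve}. A point is \emph{regular} if its orbit is defined for all times.

Fix a smooth $\xi:\XG\to\R^d$ with $\xi\circ\Delta_n=\xi+n$ that is an affine function of the angle near each point of $\Sigma$. Then $|\nabla\xi|\le C/\dist(\cdot,\Sigma)$, and $\xi$ varies by $O(1)$ along any segment of length one. Fix a fundamental domain $\cF$ on which $\xi$ is bounded.

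We call $G:\XG\to\R$ \emph{admissible} if it is bounded, vanishes where $|\xi|$ is large, and satisfies
\begin{equation}\label{eq:adm}
|G(y)-G(y')|\le C\big(\delta/\dist(y,\Sigma)\big)^{1/2}
\end{equation}
whenever $y,y'$ are joined by a segment of length $\delta\le1$. The function $\xi$ satisfies \eqref{eq:adm}. So $\chi\circ\xi$ is admissible for $\chi\in C_c^1(\R^d)$, and so is every element of $C^1_c(\XG)$.

Unless stated otherwise, the constants $C,c>0$ and all implied constants depend only on $\XG$, $\Lambda$, the choices made in this section, and $G$. They do not depend on $\theta$, $T$ or $x$.

\subsection{Cusps and drifts}

The parabolic directions of $\Lambda$ fall into finitely many orbits, called \emph{cusps}. For each cusp $\cc$ choose a vector $w_\cc$ in one of its directions, and put $V_\cc=\pm\Lambda w_\cc$ and $V=\bigcup_\cc V_\cc$. Since the cusps have disjoint horoball neighbourhoods, we can scale the $w_\cc$ so that
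\begin{equation}\label{eq:sep}
|w|\ge10,\qquad|w\wedge w'|\ge10\qquad\text{for all }w,w'\in V,\ w'\neq\pm w.
\end{equation}
For $w\in V$, the saddle connections parallel to $w$ cut $X$ into cylinders \cite{Ve}. The core curve of the $i$-th cylinder has holonomy $t_iw$ with $t_i>0$, and drift $v_i\in\Z^d$. The areas of the cylinders, the $t_i$ and, up to a common sign, the $v_i$ depend only on the cusp. Let $W\subset\R^d$ be the span of the drifts of all cusps, and let $r=\dim W$. We write $u=u_W+u_\perp$ for the orthogonal decomposition of $u\in\R^d$.

Some $D\in\Lambda$ is a multi-twist that fixes these saddle connections pointwise. Its derivative is $z\mapsto z+\mu(w\wedge z)w$, where $\mu\ne0$ can be taken to depend only on the cusp. Over the $i$-th cylinder, the lift of $D$ slides the leaf through $y$ along itself by $n_i(y)=\mu\,w\wedge(y-y_i)/t_i$ turns, where $y_i$ is a boundary point, and then applies a fixed deck transformation $\Delta_{m_i}$. The function $m_i+n_i(y)v_i$ is continuous on $X\setminus\Sigma$, because its boundary values give the deck transformation by which the lift acts over a saddle connection. Let $\mu b_w$ be this function minus its mean. Then
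\[
b_w:X\setminus\Sigma\to W,\qquad\int_Xb_w\,dm=0,\qquad db_w=\frac{v_i}{t_i}\,w\wedge dz\ \text{ on the $i$-th cylinder}.
\]
On the $i$-th cylinder, $b_w$ is uniformly distributed on a segment parallel to $v_i$, which is a point if $v_i=0$. The law of $b_w$ depends only on the cusp $\cc$ of $w$. We put $\hat b_\cc(u)=\int_Xe^{iu\cdot b_w}dm$.

\subsection{Thick scales}

Let $r_\theta$ be the rotation that makes $\theta$ vertical, and let $g_\ell=\mathrm{diag}(\ell,\ell^{-1})$. The words horizontal and vertical, and the coordinates $(w_x,w_y)$ of $w$, refer to the rotated surface. Put $\tau(w)=w_xw_y$.

A scale $\ell\in\{1,2,4,\dots\}$ is \emph{thick} if it lies in none of the intervals $(|w_y|,1/|w_x|)$, $w\in V$. By \eqref{eq:sep}, the scale $1$ is thick, and two consecutive scales that are not thick lie in the same interval. These intervals are bounded by (H2). So the thick scales form an infinite sequence $1=\ell_0<\ell_1<\cdots$. Put $a_k=\ell_{k+1}/\ell_k$. For $T\ge1$, define $K=K(\theta,T)$ by
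\[
\ell_K\le T<\ell_{K+1}.
\]

If $a_k>2$ we call $k$ a \emph{cusp step}. There is then a unique $w=w_k\in V$ with
\begin{equation}\label{eq:step}
\ell_k\le w_y<2\ell_k,\qquad\ell_{k+1}/2<1/|w_x|\le\ell_{k+1}.
\end{equation}
We write $\cc_k$ for its cusp, $v_{k,i}$ for its drifts, and $\tau_k=\tau(w_k)$. Thus $1\le a_k|\tau_k|<4$. For all other steps we set $v_{k,i}=0$. Every $w\in V$ with $w_y>1$ and $|\tau(w)|<1/2$ is one of the $w_k$.

At a cusp step, the $i$-th cylinder has horizontal width $\asymp1/\ell_k$, and an orbit needs time $\asymp\ell_{k+1}$ to cross it. Put $P_i=t_iw_y\asymp\ell_k$. The following observation will be used three times.
\begin{itemize}
\item[(C)] Let $j\in\Z$. If the orbit of $y\in\XG$ stays over the $i$-th cylinder between times $0$ and $jP_i$, then $\phi_{jP_i}y$ and $\Delta_{jv_i}y$ are joined by a horizontal segment of length $|jt_iw_x|$ over this cylinder.
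\end{itemize}

The group $\Lambda$ is geometrically finite, and by (H2) the ray $g_\ell r_\theta\Lambda$ stays within a bounded distance of the convex core. At a thick scale it is outside fixed neighbourhoods of the cusps. Hence there is a compact set $\mathcal B\subset\SL_2(\R)$, independent of $\theta$, such that
\begin{equation}\label{eq:compact}
g_{\ell_k}r_\theta=B_k\psi_k,\qquad B_k\in\mathcal B,\quad\psi_k\in\Lambda,\quad\psi_0=\mathrm{id}.
\end{equation}
So $\psi_k$ identifies the renormalized cover $g_{\ell_k}r_\theta\XG$, together with its deck group, with $B_k\XG$.

\subsection{Frobenius functions}

Let $h_k=\xi\circ\psi_k+\mathrm{const}$, with the constant chosen so that $\int_X(h_k-\xi)\,dm=0$. Define functions on $X$ with mean zero by
\[
f_k=h_k-h_{k+1},\qquad F_K=\sum_{k<K}f_k=\xi-h_K.
\]
Up to sign, these play the role of the Frobenius function and its ergodic sums in \cite{ADDS,BFRT}.

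A \emph{rectangle} is a closed rectangle with horizontal and vertical sides, immersed in $\XG$ by a local translation. In particular it meets no singularity. For a function $f$ on $\XG$, let $[f]_k$ be the least constant such that
\[
\int_0^s|f(\phi_ty)-f(\phi_ty')|\,dt\le[f]_k\,(s+\ell_k)(\ell_k\delta)^{1/2}
\]
whenever $y,y'$ are the lower corners of a rectangle of height $s$ and width $\delta\le1/\ell_k$. Put $\|f\|_{(k)}=\sup|f|+[f]_k$. We have
\begin{equation}\label{eq:semi}
[f]_k\le(\ell_j/\ell_k)^{1/2}[f]_j\quad(j\le k),\qquad[fg]_k\le[f]_k\sup|g|+[g]_k\sup|f|.
\end{equation}

\begin{lemma}\label{lem:coord}
(a) The function $h_k$ varies by $O(1)$ along vertical segments of length $\ell_k$. Moreover $[h_k]_k\le C$, and $\int_X|h_k\circ\phi_t-h_k|\,dm\le C|t|/\ell_k$.

(b) If $k$ is a cusp step, then $f_k=b_{w_k}/\tau_k+O(1)$. Otherwise $f_k=O(1)$. In particular $|u\cdot f_k|\le C\beta_k(u)$, where
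\[
\beta_k(u)=|u|+a_k\max_i|u\cdot v_{k,i}|.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:compact}, part (a) is a statement about $\xi$ on the surfaces $B\XG$, $B\in\mathcal B$. The bound on the seminorm follows from \eqref{eq:adm}, since $\dist(\cdot,\Sigma)^{-1/2}$ has bounded integral over unit segments. The last bound holds because $|\nabla\xi|$ is integrable on $X$.

For (b), note that only finitely many $\psi\in\Lambda$ lie in a given compact set, and that $\xi\circ\psi-\xi$ is bounded for each of them. If $a_k=2$, apply this to $\psi_{k+1}\psi_k^{-1}$.

At a cusp step, let $D$ be the multi-twist of $w=w_k$, and choose $n\in\Z$ with $n\mu=-1/\tau_k+O(1)$. In rotated coordinates,
\[
g_{\ell_{k+1}}D^{-n}g_{\ell_k}^{-1}=\begin{pmatrix}a_k(1+n\mu\tau_k)&-n\mu w_x^2\,\ell_k\ell_{k+1}\\ n\mu w_y^2/(\ell_k\ell_{k+1})&(1-n\mu\tau_k)/a_k\end{pmatrix},
\]
which is bounded by \eqref{eq:step}. So $\psi_{k+1}(\psi_kD^n)^{-1}$ is bounded, and $h_{k+1}=h_k\circ D^n+\mathrm{const}+O(1)$. One turn along a leaf of the $i$-th cylinder has bounded length in $B_k\XG$ and adds $v_i$ to $h_k$. Hence $h_k\circ D^n-h_k=n\mu b_w+\mathrm{const}+O(1)$. Since $f_k$ and $b_w$ have mean zero, the total constant is $O(1)$.
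\end{proof}

\subsection{Staircases, step functions and wind-tree billiards}\label{sec:ex}

The $\Z$-covers with lattice Veech group studied in \cite{HoW,HuW} are lattice covers in our sense, whether or not they contain strips.

Let $\varphi:\R/\Z\to\Z^d$ be a step function with mean zero and rational discontinuities, whose values generate $\Z^d$. Mark the discontinuities on a horizontal circle of $X=\R^2/\Z^2$. Let $\XG$ be the cover in which crossing this circle upwards at $x$ adds $\varphi(x)$. The flow in direction $(\alpha,1)$ is a constant-time suspension of $(x,n)\mapsto(x+\alpha,n+\varphi(x))$.

The relative cycle defining this cover has zero holonomy. An element of $\SL_2(\Z)$ fixing the marked points changes it by an absolute cycle with zero holonomy, which vanishes on the torus. So a congruence subgroup is homogeneous, and $\XG$ is a lattice cover. The drifts in the primitive direction $(p,q)$, $q\geq 1$, are the values of $\sum_{j<q}\varphi(x+j/q)$. The horizontal drift is zero.

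For the staircases and wind-tree models of \cite{BFRT}, one can take for $\Lambda$ a torsion-free subgroup of finite index in the group generated by the two homogeneous multi-twists. This need not be a lattice. Those of our results that assume only (H1) and (H2) then apply along its limit set.

\section{Ergodic integrals and rational ergodicity via twisted integrals}\label{sec:limit}

\subsection{Main results}\label{sec:main}

\begin{thm}\label{thm:erg}
Under (H1) and (H2), the flow $\phi_t$ on $\XG$ is conservative and ergodic.
\end{thm}

Put $\Theta_K(u)=\int_X(u_\perp\cdot F_K)^2dm$. Let $p_{\theta,T}$ be the probability distribution on $\R^d$ with characteristic function
\begin{equation}\label{eq:model}
\hat p_{\theta,T}(u)=e^{-\frac12\Theta_K(u)-\frac12K|u_W|^2}\prod_{\text{cusp steps }k<K}\hat b_{\cc_k}(u/\tau_k).
\end{equation}
It is the law of a sum of independent terms: a Gaussian, and one term for each cusp excursion. In the cases where we use it, it has a smooth density, denoted by the same letter.

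If $\Lambda$ is a lattice, each $V_\cc$ has an asymptotic density $\kappa_\cc>0$ in the plane \cite{Ve}. We will see that, for almost every $\theta$, $\Theta_K/\log T$ converges to a quadratic form $\Theta_\infty$ that is independent of $\theta$ and positive definite on $W^\perp$. Let $\cP=(\cP_\cc)$ be independent Poisson processes on $\R$ with intensities $\kappa_\cc$. Define a random probability density $p_\cP$ by
\[
\hat p_\cP(u)=e^{-\frac12\Theta_\infty(u)}\prod_\cc\prod_{\tau\in\cP_\cc}\hat b_\cc(u/\tau).
\]

\begin{thm}\label{thm:ae}
Let $\Lambda$ be a lattice, and put $a(T)=T/(\log T)^{(d+r)/2}$.
\begin{itemize}
\item[I.] There is $\delta>0$ with the following property. For almost every $\theta$ there is a set $E_\theta\subset[e,\infty)$ with $\int_{E_\theta}\frac{dT}{T\log T}<\infty$ such that, for all admissible $G$, all regular $x$ and all $T\in[e,\infty)\setminus E_\theta$,
\[
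S_TG(x)=T\,p_{\theta,T}\big(F_K(x)-\xi(x)\big)\int_{\XG}G\,dm+O\big(a(T)(\log T)^{-\delta}\big).
\]
\item[II.] Let $(\theta,x)$ have any absolutely continuous distribution, and let $G$ be admissible. Then $S_TG(x)/a(T)$ converges in distribution to $p_\cP(Z)\int G\,dm$, where $Z$ has conditional density $p_\cP$ given $\cP$.
\end{itemize}
\end{thm}

For each cusp $\cc$, let $v_\cc$ be one of its drifts. Define
\[
\sigma_\cc^2=\sum_{k\le K,\ \cc_k=\cc}\frac{\min(\ell_{k+1},T)^2}{\ell_k^2},\qquad Q_T(u)=(K+1)|u|^2+\sum_\cc\sigma_\cc^2\,(u\cdot v_\cc)^2.
\]

\begin{thm}\label{thm:re}
\begin{itemize}
\item[(i)] Assume (H1) and (H2), and that every cusp is balanced. Then for all $T\ge1$,
\[
\|S_T\one_\cF\|_\infty\asymp\int_\cF S_T\one_\cF\,dm\asymp\frac T{\sqrt{\det Q_T}}.
\]
In particular $\phi_t$ is boundedly rationally ergodic.
\item[(ii)] If $\Lambda$ is a lattice and some cusp is not balanced, then for almost every $\theta$ the flow is not weakly rationally ergodic.
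\end{itemize}
\end{thm}

These three theorems contain Theorem~\ref{thm:intro}.

\subsection{Strategy of the proof}

For $u\in[-\pi,\pi]^d$, call $f$ \emph{$u$-twisted} if $f\circ\Delta_n=e^{iu\cdot n}f$ for all $n$. Then $|f|$ is a function on $X$, and we write $\|f\|_2$ for its norm in $L^2(X)$. If $G$ is admissible, then $G_u=\sum_ne^{-iu\cdot n}G\circ\Delta_n$ is $u$-twisted, $\|G_u\|_{(0)}\le C$, and
\begin{equation}\label{eq:fourier}
S_TG(x)=\frac1{(2\pi)^d}\int_{[-\pi,\pi]^d}S_TG_u(x)\,du.
\end{equation}
Write $|s|_\T$ for the distance from $s$ to $2\pi\Z$, and put
\[
\gamma_k(u)=|u|^2+\max_i\min\big(1,\,a_k^2|u\cdot v_{k,i}|_\T^2\big).
\]

\begin{prop}\label{prop:twist}
Assume (H1) and (H2). Let $x$ be regular and $T\ge1$.
\begin{itemize}
\item[(a)] For every function $f$ on $X$ and every $j\le K$,
\[
\Big|\frac1TS_Tf(x)-\int_Xf\,dm\Big|\le Ce^{-c(K-j)}\|f\|_{(j)}.
\]
\item[(b)] For every $u$-twisted function $f$,
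\[
\frac1T|S_Tf(x)|\le C\exp\Big(-c\sum_{k<K}\gamma_k(u)\Big)\|f\|_{(0)}.
\]
\end{itemize}
\end{prop}

The proof is in Section~\ref{sec:twist}. Part (b) confines the integral \eqref{eq:fourier} to small $u$. Part (a) shows that $\phi_t$ is ergodic on $X$ and that the $f_k$ are weakly dependent, which lets us compute the integrand for small $u$.

\begin{lemma}\label{lem:dec}
(a) Let $j\le k$, and let $f,g$ be functions on $X$ with $\|f\|_{(j)}\le1$, $|g|\le1$ and $\int_X|g\circ\phi_t-g|\,dm\le|t|/\ell_k$ for all $t$. Then $|\int fg-\int f\int g|\le Ce^{-c(k-j)}$.

(b) We have $|\int_X(u\cdot f_j)(u\cdot f_k)\,dm|\le Ce^{-c|k-j|}\beta_j(u)\beta_k(u)$. Consequently, for every finite set $I$ of indices,
\[
\Big\|\sum_{k\in I}u\cdot f_k\Big\|_2^2\le C\sum_{k\in I}\beta_k(u)^2.
\]
\end{lemma}

\begin{proof}
Let $i=\lfloor(j+k)/2\rfloor$. For $0\le t\le\ell_i$, invariance of $m$ gives $\int fg=\int(f\circ\phi_t)g+O(\ell_i/\ell_k)$. Average over $t$ and apply Proposition~\ref{prop:twist}(a) with $T=\ell_i$. This proves (a).

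By Lemma~\ref{lem:coord} and \eqref{eq:semi}, $\|u\cdot f_j\|_{(j+1)}\le C\beta_j(u)$ and $\int|f_k\circ\phi_t-f_k|\le C|t|/\ell_k$. So (b) follows from (a).
\end{proof}

\subsection{A local limit theorem}

Fix $\eps=1/(100d)$. Put $a_k^*=a_k$ if some $v_{k,i}$ is non-zero, and $a_k^*=1$ otherwise. An index $k\le K$ is \emph{large} if $a_k^*>K^{2/3}$. We call $(\theta,T)$ \emph{good} if $K$ exceeds a suitable constant and the following hold.
\begin{itemize}
\item[(G1)] $\sum_{k\le K}\min(a_k^*,K^{2/3})^2\le K^{1.7}$.
\item[(G2)] The large indices are at distance at least $K^{1/20}$ from each other, from $0$ and from $K$.
\item[(G3)] Each cusp with a non-zero drift has at least $K^{\eps/2}$ steps $k<K$ with $a_k\ge K^{1-\eps}$.
\end{itemize}
Let $\mathfrak M=\{u:|u_W|\le K^{-1+\eps},\ |u_\perp|\le K^{-1/2+\eps}\}$. Note that $G_0=\sum_nG\circ\Delta_n$.

\begin{prop}\label{prop:llt}
Assume (H1) and (H2). Let $(\theta,T)$ be good and $G$ admissible. Then $\Theta_K(u)\ge cK|u_\perp|^2$, and
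\begin{equation}\label{eq:char}
\int_XG_0\,e^{iu\cdot F_K}dm=\hat p_{\theta,T}(u)\int_{\XG}G\,dm+O(K^{-1/20})\qquad\text{for }u\in\mathfrak M.
\end{equation}
Moreover, for every regular $x$,
\begin{equation}\label{eq:llt}
\frac1TS_TG(x)=p_{\theta,T}\big(F_K(x)-\xi(x)\big)\int_{\XG}G\,dm+O\big(K^{-(d+r)/2-\eps}\big).
\end{equation}
\end{prop}

If $W=0$, all large $T$ are good and $p_{\theta,T}$ is Gaussian. In particular, for $\Lambda$ generated by a pseudo-Anosov map, \eqref{eq:llt} gives the Gaussian leading term of \cite{ADDS,BFRT} for every $d$.

\begin{proof}
Let $L=\lceil K^{1/100}\rceil$. In the first two steps, $u\in\mathfrak M$.

\textbf{Step 1: proof of \eqref{eq:char}.}
By (G1) there are at most $K^{0.37}$ large indices. Remove from $[0,K)$ all indices within distance $L$ of a large index or of a multiple of $\lceil K^{1/4}\rceil$. This removes $O(K^{0.76})$ indices. The others form intervals $B$ of length at most $K^{1/4}$. Put $f_B=\sum_{k\in B}f_k$. By Lemma~\ref{lem:dec}(b) and (G1), the functions
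\begin{equation}\label{eq:rem}
u_\perp\cdot\Big(F_K-\sum_Bf_B\Big)\qquad\text{and}\qquad u_W\cdot\Big(F_K-\sum_{k\text{ large}}f_k\Big)
\end{equation}
have $L^2$ norms $O(K^{-1/2+\eps+0.38})$ and $O(K^{-1+\eps+0.85})$. Both are $O(K^{-0.11})$. Up to this error, the left side of \eqref{eq:char} is the integral of
\[
G_0\prod_Be^{iu_\perp\cdot f_B}\prod_{k\text{ large}}e^{iu_W\cdot f_k}.
\]

Each factor after $G_0$ has the form $e^{iu'\cdot(h_j-h_k)}$ for an interval of indices $[j,k)$. By Lemma~\ref{lem:coord}(a), its norm $\|\cdot\|_{(k)}$ is bounded, and composing it with $\phi_t$ changes it by $O(|t|/\ell_j)$ in $L^1$. These intervals are separated from each other and from $0$ by at least $L$ indices. We split off the factors one at a time, in order, using Lemma~\ref{lem:dec}(a) and \eqref{eq:semi}. This shows that the integral of the product is the product of the integrals, up to $O(K^3e^{-cL})$.

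Let $s_B=\|u_\perp\cdot f_B\|_2^2$. Since $\beta_k(u_\perp)=|u_\perp|$, we have $|u_\perp\cdot f_B|\le CK^{-1/4+\eps}$ and $\sum_Bs_B\le CK^{2\eps}$. Taylor's formula gives
\[
\prod_B\int_Xe^{iu_\perp\cdot f_B}dm=e^{-\frac12\sum_Bs_B}+O(K^{-1/4+3\eps}).
\]
By Lemma~\ref{lem:dec}(b) and the bound on \eqref{eq:rem}, $\sum_Bs_B=\Theta_K(u)+O(K^{\eps-0.11})$.

For large $k$, Lemma~\ref{lem:coord}(b) gives $\int e^{iu_W\cdot f_k}=\hat b_{\cc_k}(u/\tau_k)+O(|u_W|)$, and these errors sum to $O(K^{-1/2})$. Finally, the $b_w$ have mean zero. So by (G1), the product of $e^{-K|u_W|^2/2}$ and the factors of \eqref{eq:model} with $k$ not large is $1+O(|u_W|^2K^{1.7})$. This proves \eqref{eq:char}.

\textbf{Step 2: from time averages to space averages.}
Since $G$ vanishes where $|\xi|$ is large, $G_u=e^{iu\cdot\xi}G_0+O(|u|)$. Write $\xi=h_{K-L}+F_{K-L}$. No index in $[K-L,K]$ is large, so
\[
\sum_{k=K-L}^K\beta_k(u)=O(K^{-1/4}).
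\]
Also, $h_{K+1}$ varies by $O(1)$ along the orbit of $x$ up to time $T$. Hence $u\cdot h_{K-L}(\phi_tx)=u\cdot h_K(x)+O(K^{-1/4})$ for $0\le t\le T$.

The function $G_0e^{iu\cdot F_{K-L}}$ on $X$ has bounded norm $\|\cdot\|_{(K-L)}$. Apply Proposition~\ref{prop:twist}(a) to it, and then replace $F_{K-L}$ by $F_K$. The result is
\begin{equation}\label{eq:timespace}
\frac1TS_TG_u(x)=e^{iu\cdot h_K(x)}\int_XG_0\,e^{iu\cdot F_K}dm+O(K^{-1/4}).
\end{equation}

Now take $\int G=1$ and $u\in W^\perp$ with $|u|=R/\sqrt K$. By \eqref{eq:char}, \eqref{eq:timespace} and Proposition~\ref{prop:twist}(b),
\[
e^{-\Theta_K(u)/2}\le Ce^{-cR^2}+O(K^{-1/20}).
\]
For a large fixed $R$ this gives $\Theta_K(u)\ge1$, which is the lower bound on $\Theta_K$.

\textbf{Step 3: Fourier inversion.}
If $|u|>K^{-1/2+\eps}$, both $|S_TG_u|/T$ and $|\hat p_{\theta,T}(u)|$ are $O(e^{-cK|u|^2})$. Every other $u\notin\mathfrak M$ is small and has $|u_W|>K^{-1+\eps}$. So some drift $v$ satisfies $|u\cdot v|_\T=|u\cdot v|\ge cK^{-1+\eps}$. Each step that (G3) provides for the cusp of $v$ has $\gamma_k(u)\ge c$ and $|\hat b_{\cc_k}(u/\tau_k)|\le1-c$. Both quantities are then $O(\exp(-cK^{\eps/2}))$.

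Thus the complement of $\mathfrak M$ is negligible, both in \eqref{eq:fourier} and in the inversion formula for $p_{\theta,T}$ at the point $-h_K(x)=F_K(x)-\xi(x)$. On $\mathfrak M$ use \eqref{eq:timespace} and \eqref{eq:char}. The volume of $\mathfrak M$ is $O(K^{-(d+r)/2+d\eps})$, and \eqref{eq:llt} follows.
\end{proof}

For a lattice we need to know how $p_{\theta,T}$ depends on $\theta$. Put $N=\log T$, so that $K\le2N$. Let $D_T$ be the linear map that multiplies $W$ by $N$ and $W^\perp$ by $\sqrt N$. Put
\[
\tilde p_{\theta,T}(z)=N^{(d+r)/2}\,p_{\theta,T}(D_Tz).
\]
Call $(\theta,T)$ \emph{typical} if it is good and $K\ge N/(3\log N)$. The next proposition is proved in the Appendix.

\begin{prop}\label{prop:stat}
Let $\Lambda$ be a lattice.
\begin{itemize}
\item[(a)] The set of $\theta$ for which $(\theta,T)$ is not typical has measure $O(N^{-c})$.
\item[(b)] For almost every $\theta$, $K\asymp N$ for large $T$, and $\Theta_K/N\to\Theta_\infty$. The limit is independent of $\theta$ and positive definite on $W^\perp$.
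\item[(c)] Almost surely, $p_\cP$ is a probability density and $\hat p_\cP$ decays exponentially. If $\theta$ is uniform in any arc, then $\tilde p_{\theta,T}$ converges in distribution to $p_\cP$ in $C_0(\R^d)$ with the uniform norm.
\end{itemize}
\end{prop}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:erg}]
Constants may depend on $\theta$ in this proof. Let $H\subset\Z^d$ be generated by the drifts of those cusps $\cc$ for which $\{a_k:\cc_k=\cc\}$ is unbounded. Let $\bar H$ be the intersection of $\Z^d$ with the real span of $H$.

\textbf{Step 1: bounded invariant functions are $H$-invariant.} This is the strip argument of \cite{HuW}. Let $f$ be bounded and invariant. Take a sequence of steps $k$ in one cusp with $a_k\to\infty$, and for each of them a cylinder with the same drift $v$. Let $M_k\subset\cF$ lie over the middle third of this cylinder. Define
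\[
g=\sum_n2^{-|n|}\,|f\circ\Delta_v-f|\circ\Delta_n.
\]
We use (C) with $j=1$. The length of the horizontal segment tends to zero, and horizontal translation is continuous in $L^1$ on sets of finite measure. Hence $\int_{M_k}g\,dm\to0$. As $m(M_k)\ge c$, the zero set of $g$ has positive measure. This set is invariant under the flow and the deck group, and $\phi_t$ is ergodic on $X$. So $g=0$ almost everywhere.

\textbf{Step 2: the flow on $X'=\XG/\bar H$ is ergodic.} The surface $X'$ is a $\Z^{d'}$-cover satisfying (H1) and (H2), and we may assume $d'\ge1$. In this step all notation refers to $X'$. By the choice of $H$, $\beta_k(u)\le C|u|$ for all $k$. Let $T=\ell_K$. Since $\xi=F_K+h_K$, Lemmas~\ref{lem:coord}(a) and~\ref{lem:dec}(b) give
\[
\|\xi\circ\phi_t-\xi\|_2^2\le CK\qquad\text{for }|t|\le T.
\]
Let $G$ be admissible, let $n\in\Z^{d'}$, and put $g_T=S_T(G-G\circ\Delta_n)/T$. By Plancherel's formula and Proposition~\ref{prop:twist}(b),
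\[
\int_{X'}g_T^2\,dm\le C_n\int|u|^2e^{-cK|u|^2}du\le C_nK^{-d'/2-1}.
\]
Use the Cauchy--Schwarz inequality on $\{|\xi|\le R\sqrt K\}$ and Chebyshev's inequality on its complement. This gives $\int|g_T|\le C_n(R^{d'/2}K^{-1/2}+R^{-2})$ for large $K$. So $g_T\to0$ in $L^1(X')$.

For bounded invariant $f$ we get $\int f\,(G-G\circ\Delta_n)=\int fg_T\to0$. Thus $f$ is deck-invariant, and hence constant.

\textbf{Step 3.} By Step 1, the finite group $\bar H/H$ acts on the bounded invariant functions on $\XG$. It suffices to consider a non-zero invariant $f$ that transforms by a character of this group. The functions $\bar f\cdot f\circ\Delta_n$ descend to $X'$, so they are constant by Step 2. Hence $f$ is $u$-twisted for some $u$. If $u\ne0$, Proposition~\ref{prop:twist}(b) shows that $f$ is orthogonal to every $G_u$, which is impossible. So $u=0$, and $f$ is constant.

Finally, an ergodic flow whose orbits have measure zero is conservative.
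\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ae}]
Let $E_\theta$ be the set of $T\ge e$ for which $(\theta,T)$ is not typical. Since $\int_1^\infty N^{-1-c}dN<\infty$, Proposition~\ref{prop:stat}(a) and Fubini's theorem show that $E_\theta$ has the required size for almost every $\theta$. Item I now follows from \eqref{eq:llt}.

For item II we first prove the following statement.
\begin{itemize}
\item[($*$)] Let $(\theta_n,T_n)$ be typical, with $T_n\to\infty$. Suppose that $\tilde p_{\theta_n,T_n}$ converges uniformly to a probability density $p$. Then, under any absolutely continuous probability on $\XG$, $S_{T_n}G/a(T_n)$ converges in distribution to $p(Z)\int G\,dm$, where $Z$ has density $p$.
\end{itemize}
By approximation in $L^1$, we may assume that the probability has an admissible density. Apply \eqref{eq:char} to this density at the frequency $D_{T_n}^{-1}u$, which lies in $\mathfrak M$ for large $n$. Together with Scheff\'e's lemma, this shows that $D_{T_n}^{-1}(F_K-\xi)$ converges in distribution to $Z$. By \eqref{eq:llt},
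\[
\frac{S_{T_n}G}{a(T_n)}=p\big(D_{T_n}^{-1}(F_K-\xi)\big)\int G\,dm+o(1).
\]
As $p$ is continuous, ($*$) follows.

Again by approximation in $L^1$, it is enough to prove II when $\theta$ is uniform in an arc and independent of $x$. Given $T_n\to\infty$, use Proposition~\ref{prop:stat} and Skorokhod's theorem to couple copies $\theta_n$ of $\theta$ with $\cP$. We can do this so that, almost surely, $(\theta_n,T_n)$ is eventually typical and $\tilde p_{\theta_n,T_n}\to p_\cP$. Now apply ($*$) and bounded convergence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:re}(i)]
Since $m(\cF)=1$, it suffices to bound the mean from below and the supremum from above.

\textbf{Lower bound.} For $|t|\le T$, write
\[
\xi\circ\phi_t-\xi=(F_K\circ\phi_t-F_K)+(f_K\circ\phi_t-f_K)+(h_{K+1}\circ\phi_t-h_{K+1}).
\]
The last term is bounded. So is the middle term, unless $K$ is a cusp step. In that case $u\cdot b_{w_K}/\tau_K$ changes along the flow at speed $O(|u\cdot v_{\cc_K}|/\ell_K)$, because the cusp is balanced. Lemmas~\ref{lem:coord}(b) and~\ref{lem:dec}(b) therefore give
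\[
\|u\cdot(\xi\circ\phi_t-\xi)\|_2^2\le CQ_T(u).
\]
By Chebyshev's inequality, half of the mass of the probability density $S_T\one_\cF/T$ lies in $\{\xi\cdot Q_T^{-1}\xi\le C\}$. This set has measure $O(\sqrt{\det Q_T})$. By the Cauchy--Schwarz inequality,
\[
\frac{cT^2}{\sqrt{\det Q_T}}\le\int_{\XG}(S_T\one_\cF)^2dm=2\int_0^T(T-t)\,m(\cF\cap\phi_{-t}\cF)\,dt\le2T\int_\cF S_T\one_\cF\,dm.
\]

\textbf{Upper bound.} We treat the longest excursion in each cusp by positivity and the others by Fourier analysis. The outcome resembles Kesten's concentration inequality \cite{Ke69}.

Consider only the cusps with $\sigma_\cc v_\cc\ne0$. Let $A_\cc^2$ be the largest term in the sum defining $\sigma_\cc^2$. Let $\nu_\cc$ be the law of $(j_1-j_2)v_\cc$, where $j_1,j_2$ are independent and uniform in $\{0,\dots,\lceil C_0A_\cc\rceil\}$, and $C_0$ is a large constant. For a finitely supported probability $\nu$ on $\Z^d$ put
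\[
G^{\nu,R}(y)=\nu\{n:|\xi(y)-n|\le R\},\qquad M(\nu,R)=\sup_{x\text{ regular}}S_TG^{\nu,R}(x).
\]
We claim that
\begin{equation}\label{eq:smooth}
M(\nu,R)\le C\,M(\nu*\nu_\cc,R+C).
\end{equation}

Take the cylinders of the step at which $A_\cc$ is attained, and let $y$ lie over the $i$-th one. For one of the two signs, the orbit of $y$ stays over this cylinder up to time $\pm jP_i$ for all $0\le j\le cA_\cc$. Also $jP_i\le T$ if $c$ is small. By (C),
\[
\xi(\phi_{\pm jP_i}y)=\xi(y)+n_j+O(1),
\]
where $n_j$ is an integer multiple of $v_\cc$ nearest to $\pm jv_i$. So the part of $S_TG^{\nu,R}(x)$ that comes from a given $i$ and a given sign is, for each such $j$, at most
\[
\int_{-T}^{2T}G^{\nu*\delta_{n_j},R+C}(\phi_tx)\,dt.
\]
Now average over $j$. Because $v_i$ is a non-zero real multiple of $v_\cc$, the average of the $\delta_{n_j}$ is at most $C\nu_\cc$. This proves \eqref{eq:smooth}.

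Start from $\one_\cF\le G^{\delta_0,C}$ and apply \eqref{eq:smooth} once for each cusp. Let $\nu$ be the convolution of all the $\nu_\cc$. We have $G^{\nu,C}\le\sum_n\nu(n)\,G\circ\Delta_{-n}$ for a fixed admissible $G$. By \eqref{eq:fourier} and Proposition~\ref{prop:twist}(b),
\[
\|S_T\one_\cF\|_\infty\le CT\int_{[-\pi,\pi]^d}\prod_\cc|\hat\nu_\cc(u)|\,\exp\Big(-c\sum_{k\le K}\gamma_k(u)\Big)du.
\]
The term $k=K$ could be included because $\gamma_K$ is bounded.

Put $s_\cc=|u\cdot v_\cc|_\T$. We have $|\hat\nu_\cc(u)|\le C/(1+A_\cc^2s_\cc^2)$, and
\[
\sum_{k\le K}\gamma_k(u)\ge(K+1)|u|^2+\sum_\cc\sigma_\cc^2\min(s_\cc^2,A_\cc^{-2}).
\]
Treating the cases $As\le1$ and $As>1$ separately, one finds that
\[
\frac{\exp(-c\sigma^2\min(s^2,A^{-2}))}{1+A^2s^2}\le\frac C{1+\sigma^2s^2}\qquad\text{for }\sigma\ge A.
\]
So the integrand is at most $C\prod_{(\sigma,v)}(1+\sigma^2|u\cdot v|_\T^2)^{-1}$. Here $(\sigma,v)$ runs over the pairs $(\sigma_\cc,v_\cc)$ and the pairs $(\sqrt{K+1},e)$ with $e$ a standard basis vector.

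Keep any $d$ of these factors whose vectors $v$ are linearly independent. The linear forms $u\cdot v$ then define a measure preserving endomorphism of the torus. Hence the integral is at most $C$ divided by the product of the $d$ corresponding numbers $\sigma$. By the Cauchy--Binet formula, the largest such product is comparable to $\sqrt{\det Q_T}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:re}(ii)]
Let $\mathcal S$ be the set of probability densities in the support of the law of $p_\cP$ in $C_0(\R^d)$.

\textbf{Step 1: almost every direction sees all of $\mathcal S$.} Let $U$ be an open set meeting $\mathcal S$. Consider the $\theta$ such that, for infinitely many integers $T$, the pair $(\theta,T)$ is typical and $\tilde p_{\theta,T}\in U$. By Proposition~\ref{prop:stat} and Fatou's lemma, they fill at least a proportion $\mathbb P(p_\cP\in U)>0$ of every arc. So they have full measure. Using a countable base, we conclude that for almost every $\theta$, every $p\in\mathcal S$ is a limit of $\tilde p_{\theta,T_n}$ along typical integer times $T_n\to\infty$.

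\textbf{Step 2: a necessary condition.} Fix such a $\theta$, and suppose that the flow is weakly rationally ergodic with respect to $F$. By the Vitali--Hahn--Saks theorem there is $\eta>0$ such that
\begin{equation}\label{eq:ui}
\int_AS_T\one_F\,dm\le\tfrac12a_T(F)
\end{equation}
for all integers $T\geq 1$ and all $A\subset F$ with $m(A)\le\eta\,m(F)$.

Let $p\in\mathcal S$, and let $T_n$ be as in Step 1. View $Y_n=S_{T_n}\one_F/(m(F)a(T_n))$ as a random variable on $F$ with its normalized measure. By ($*$), Theorem~\ref{thm:erg} and Hopf's theorem, $Y_n$ converges in distribution to $p(Z)$. Suppose that $\mathbb P(p(Z)\ge q)<\eta$. Then \eqref{eq:ui} applies to $A=\{Y_n\ge q\}$ for large $n$, and gives $\mathbb EY_n\le2q$. By Fatou's lemma, $\int p^2=\mathbb E\,p(Z)\le2q$. Therefore
\begin{equation}\label{eq:nec}
\mathbb P\Big(p(Z)\ge\frac13\int p^2\Big)\ge\eta\qquad\text{for all }p\in\mathcal S.
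\end{equation}

\textbf{Step 3: the condition fails.} Let $w$ belong to an unbalanced cusp $\cc$. Number its cylinders so that $\varrho=\dim\R v_1\in\{0,1\}$ is minimal. Fix $p_0\in\mathcal S$ such that $\hat p_0$ decays exponentially. Let $p$ be the convolution of $p_0$ with the law of $A\sum_{j=1}^nb_w(y_j)$, where the $y_j$ are independent and uniform in $X$, and $A\ge2$.

Then $p\in\mathcal S$. Indeed, adding to $\cP_\cc$ $n$ independent points, uniform in a small interval around $1/A$, gives a process whose law is absolutely continuous with respect to that of $\cP_\cc$.

Condition on the cylinders that contain the $y_j$. This writes $p$ as a mixture, with weights that do not depend on $A$. The Fourier transform of the component in which all $y_j$ lie in the first cylinder has modulus at least $1/2$ on a set of volume $c_nA^{-\varrho}$. By Plancherel's formula,
\[
q:=\frac13\int p^2\ge c_n'A^{-\varrho}.
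\]
Since $\cc$ is not balanced, the components whose drifts span a space of dimension at most $\varrho$ have total weight $O(e^{-cn})$. Each other component is $O((A^{-1}\log A)^{\varrho+1})$ uniformly, by Fourier inversion. The set $\{p\ge q\}$ has volume at most $1/q$. Hence
\[
\mathbb P(p(Z)\ge q)\le Ce^{-cn}+C_nA^{-1}(\log A)^2.
\]
Taking first $n$ and then $A$ large contradicts \eqref{eq:nec}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:walk}]
We use the covers of Section~\ref{sec:ex}, with $V$ a fixed multiple of the set of primitive vectors $(p,q)$. The Birkhoff sums of the map and the ergodic integrals of its suspension agree up to a constant factor and a bounded error, so the arguments above apply to both.

For \eqref{eq:skew}, a direction with $q$ odd has two cylinders of area $1/2$, with drifts $1$ and $-1$. A direction with $q$ even has drift zero. So all cusps are balanced. The cusp steps correspond to the convergents with $q_{j+1}/q_j$ large, and then $\ell_k\asymp q_j$ and $\ell_{k+1}\asymp q_{j+1}$. Also $K+1\asymp\#\{j:q_j\le T\}$, and of two consecutive $q_j$ at least one is odd. So Theorem~\ref{thm:re}(i) gives (a).

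The quotient $b_w/\tau(w)$ does not depend on the scaling of $w$, so for (b) we may compute with primitive vectors. Those with $q$ odd have density $4/\pi^2$, and for them $b_w$ is uniform in $[-\frac14,\frac14]$. Now (b) is Theorem~\ref{thm:ae} with $d=r=1$ and $s=2|\tau|$.

In (c), the direction $(0,1)$ has drifts $1$, $-1$ and $0$. Apply Theorems~\ref{thm:erg} and~\ref{thm:re}(ii).
\end{proof}

\subsection{Proof of Proposition~\ref{prop:twist}}\label{sec:twist}

Choose $\eps_0\in(0,1)$ so that no surface $BX$, $B\in\mathcal B$, has a saddle connection of length at most $10\eps_0$. In these surfaces, rectangles with sides at most $2\eps_0$ are embedded. Moreover:
\begin{itemize}
\item[(R)] Every horizontal or vertical segment of length at most $2\eps_0$ that avoids $\Sigma$ is a side of a rectangle whose other side has length $\eps_0$.
\end{itemize}
Indeed, if singularities blocked the rectangles on both sides of the segment, there would be a short saddle connection.

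\begin{lemma}\label{lem:poinc}
Let $B\in\mathcal B$, and let $g$ be a $u$-twisted function on $B\XG$ with $\|g\|_2<\infty$. Suppose that each horizontal or vertical translation of length at most $\eps_0$ changes $g$ by at most $\omega$ in $\|\cdot\|_2$. Then:
\begin{itemize}
\item[(a)] $|u|\,\|g\|_2\le C\omega$;
\item[(b)] if $u=0$ and $\int_Xg\,dm=0$, then $\|g\|_2\le C\omega$;
\item[(c)] $m(M)^{1/2}\|g\|_2\le\|g\|_{L^2(M)}+C\omega$ for every measurable $M\subset X$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $S$ be an open square with horizontal and vertical sides of length at most $\eps_0$, and let $g_S$ be the mean of $g$ on $S$. Join two points of $S$ by a horizontal and a vertical segment, and integrate over both points. This gives $\|g-g_S\|_{L^2(S)}\le2\omega$. So $|g_S-g_{S'}|\le C\omega$ whenever $m(S\cap S')\ge c$.

Cover $BX\setminus\Sigma$ by a bounded number of squares as follows. Near a point of $\Sigma$, use the squares of side $\eps_0$ that have this point as the midpoint of a side. Elsewhere, use squares of side $\eps_0/10$ centred at the points of an $\eps_0/100$-net of $\{\dist(\cdot,\Sigma)\ge\eps_0/4\}$.

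Fix a lift $S_0$ of one square. Since $\XG$ is connected and $\mathcal B$ is compact, $S_0$ can be joined to some lift of every square, and to $\Delta_eS_0$ for each standard basis vector $e$, by chains of lifted squares of bounded length, in which consecutive squares overlap in area at least $c$.

Let $z=g_{S_0}$. We obtain $\|g-z\|_{L^2(\Omega)}\le C\omega$ on a fundamental domain $\Omega$, and $|1-\exp(iu\cdot e)|\,|z|\le C\omega$ for each $e$. All three claims follow.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:twist}]
We prove both parts together. In (a) we may assume $\int f=0$, and we put $u=0$ and $\gamma_k=1$. In (b) we put $j=0$ and $\gamma_k=\gamma_k(u)$. Normalize so that $\|f\|_{(j)}=1$, and let $\eta_k=2^{-(k-j)/2}$ for $k\ge j$. By \eqref{eq:semi},
\begin{equation}\label{eq:hol}
|S_sf(y)-S_sf(y')|\le2\ell_k\eta_k
\end{equation}
whenever $y,y'$ are the lower corners of a rectangle of height $s\le\ell_k$ and width at most $1/\ell_k$.

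\textbf{Step 1: a monotone quantity.} The flow acts unitarily on $u$-twisted functions. Let $\sigma_f$ be the spectral measure of $f$, and put
\[
\mathcal E_k=\int_\R\frac{d\sigma_f(\lambda)}{1+\ell_k^2\lambda^2}\le1.
\]
The average of $|e^{is\lambda}-1|^2/(\ell_k\lambda)^2$ over $s\in[0,\eps_0\ell_k]$ is at least $c/(1+\ell_k^2\lambda^2)$. So we can choose $s\le\eps_0\ell_k$ such that $g=S_sf/\ell_k$ satisfies
\begin{equation}\label{eq:big}
\|g\|_2^2\ge c\,\mathcal E_k.
\end{equation}
For $|t|\le\ell_{k+1}$, since $\ell_{k+1}\ge2\ell_k$,
\begin{equation}\label{eq:vert}
\|g\circ\phi_t-g\|_2^2\le C\int\frac{\ell_{k+1}^2\lambda^2\,d\sigma_f(\lambda)}{(1+\ell_{k+1}^2\lambda^2)(1+\ell_k^2\lambda^2)}\le C(\mathcal E_k-\mathcal E_{k+1}).
\end{equation}
Put $\omega^2=\mathcal E_k-\mathcal E_{k+1}+\eta_k^2$. In the next two steps we show that
\begin{equation}\label{eq:gap}
\gamma_k\|g\|_2^2\le C\omega^2.
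\end{equation}

\textbf{Step 2: the gain at a thick scale.} Let $y'$ be a horizontal translate of $y$ by at most $\eps_0/\ell_k$. By (R), for almost every $y$ the segment $yy'$ is the lower or the upper side of a rectangle of height $t=\eps_0\ell_k$. In either case, \eqref{eq:hol} gives
\[
|g(y)-g(y')|\le2\eta_k+|g-g\circ\phi_{-t}|(y)+|g-g\circ\phi_{-t}|(y').
\]
Together with \eqref{eq:vert}, this shows that Lemma~\ref{lem:poinc} applies to $g$ on $B_k\XG$, with $C\omega$ in place of $\omega$. This proves \eqref{eq:gap} in case (a). In case (b) it gives $|u|\,\|g\|_2\le C\omega$, which is \eqref{eq:gap} as long as $a_k\le C$.

\textbf{Step 3: the gain in a long excursion.} Suppose that $a_k$ is large, and let $M$ be the middle third of the $i$-th cylinder of $w_k$. Let $y$ lie over $M$, and let $0\le n\le ca_k$ be an integer. By (C), the points $\phi_{nP_i}y$ and $\Delta_{nv_i}y$ are the lower corners of a rectangle of height $s$ and width at most $1/\ell_k$ over the cylinder. So \eqref{eq:hol} gives
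\[
|g(\phi_{nP_i}y)-e^{inu\cdot v_i}g(y)|\le2\eta_k.
\]
Since $nP_i\le\ell_{k+1}$, \eqref{eq:vert} yields $|1-e^{inu\cdot v_i}|\,\|g\|_{L^2(M)}\le C\omega$. For a suitable $n$, the first factor is at least $c\min(1,a_k|u\cdot v_i|_\T)$. As $m(M)\ge c$, Lemma~\ref{lem:poinc}(c) completes the proof of \eqref{eq:gap}.

By \eqref{eq:big} and \eqref{eq:gap},
\[
\mathcal E_{k+1}\le(1-c\gamma_k)\,\mathcal E_k+\eta_k^2.
\]
Decrease $c$ so that $c\gamma_k\le1/4$ always, and put $\Pi_k=\prod_{j\le i<k}(1-c\gamma_i)^{1/2}$. Then $\eta_k^2\le(2/3)^{k-j}\Pi_k^2$. Iterating the inequality gives
\begin{equation}\label{eq:L2}
\mathcal E_k^{1/2}+\eta_k\le C\,\Pi_k.
\end{equation}

\textbf{Step 4: from $L^2$ to every orbit.} Let $\Psi(t)=S_tf(x)$, and let $\Psi_k(t)$ be the average of $\Psi$ over $[t,t+\eps_0\ell_k]$. For $0\le s\le\eps_0\ell_k$, the difference $\Psi_k(t+s)-\Psi_k(t)$ is the average of $S_sf$ over a vertical segment of length $\eps_0\ell_k$.

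Apply (R) to the segment of twice this length with the same starting point. By \eqref{eq:hol}, the average differs by at most $2\ell_k\eta_k$ from the average of $S_sf$ over a rectangle of area $\eps_0^2$ that embeds in $X$. Also $\|S_sf\|_2\le C\ell_k\mathcal E_k^{1/2}$ by the spectral theorem. By \eqref{eq:L2}, the difference is $O(\ell_k\Pi_k)$. Subdividing longer intervals, we get
\[
|\Psi_k(t+s)-\Psi_k(t)|\le C(s+\ell_k)\,\Pi_k\qquad\text{for all }s\ge0.
\]

Now $\Psi_{k+1}(t)$ is the mean of the values $\Psi_k(t+n\eps_0\ell_k)$ for $0\le n<a_k$. So $|\Psi_{k+1}-\Psi_k|\le C\ell_{k+1}\Pi_k$. Also $|\Psi_j-\Psi|\le\ell_j$. Using these bounds at $t=0$ and at $t=T$, we obtain
\[
|S_Tf(x)|\le C\Big(\ell_j+\sum_{j\le k<K}\ell_{k+1}\Pi_k+T\,\Pi_K\Big).
\]
For $j\le k\le K$ we have $\ell_k\le2^{k-K}T$ and $\Pi_k\le(4/3)^{(K-k)/2}\Pi_K$. Since $\Pi_j=1$, the right side is $O(T\,\Pi_K)$. This proves both parts.
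\end{proof}

\appendix
\section{Statistics of cusp excursions. Proof of Proposition~\ref{prop:stat}}

Throughout, $\Lambda$ is a lattice. The Poisson behaviour of deep excursions is classical in spirit. We derive the form we need from the effective equidistribution of $V_\cc$: there are $\delta>0$ and an integer $j$ such that, for smooth $\chi$ on the unit circle and $R\geq 1$,
\[
\sum_{w\in V_\cc,\ |w|\le R}\chi(w/|w|)=\frac{\kappa_\cc R^2}2\int\chi+O\big(R^{2-\delta}\|\chi\|_{C^j}\big).
\]
This is \cite[Theorem 15(2)]{PP}, applied to the common perpendiculars from a ball to a horoball; see also \cite{BNRW}. Smooth the indicator functions of arcs, and approximate convex sets by unions of cells of a polar grid. With a smaller $\delta$, this gives
\begin{equation}\label{eq:count}
\#(gV_\cc\cap\Omega)=\kappa_\cc\,\mathrm{area}(\Omega)+O(R^{2-\delta}),
\end{equation}
uniformly over convex subsets $\Omega$ of the disc of radius $R$, and over $g\Lambda$ in a compact subset of $\SL_2(\R)/\Lambda$.

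Call $w\in V$ an \emph{excursion} of $\theta$ if $w_y>1$ and $|\tau(w)|<1$. Say that an interval $J$ has \emph{size} $A\ge10$ if $J\subset\pm[1/A,2/A]$ and $|J|\ge A^{-2}$. Let $I(w,J)$ be the set of $\theta$ for which $w$ is an excursion with $\tau(w)\in J$. If $\beta$ is the angle between $w$ and $\theta$, then $\tau(w)=\frac12|w|^2\sin2\beta$. So $I(w,J)$ is an arc of length $|J|\,|w|^{-2}(1+O(|w|^{-4}))$, within distance $|w|^{-2}$ of the direction of $w$.

\begin{lemma}\label{lem:count}
Let $J_0$ have size $A_0$, and let $J$ have any size. Let $w_0\in V$, $I=I(w_0,J_0)$ and $\ell=A_0|w_0|$. Then
\[
\sum_{w\in V_\cc,\ |w_0|<|w|\le T}|I\cap I(w,J)|=\kappa_\cc|I|\,|J|\big(\log^+(T/\ell)+O(1)\big).
\]
For a fixed arc $I$, the same formula holds for the sum over all $|w|\le T$, with $\ell=1$ and a constant depending on $I$.
\end{lemma}

\begin{proof}
By \eqref{eq:sep}, only vectors with $|w|\ge c\ell$ contribute. Cut $I$ into arcs $I'$ of length $\asymp\ell^{-2}$, and take $\theta\in I'$. The vector $g_\ell r_\theta w_0$ has length $\asymp1$. By \eqref{eq:sep}, $g_\ell r_\theta V$ then contains no very short vector, so $g_\ell r_\theta\Lambda$ lies in a fixed compact set.

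The matrix $g_\ell r_\theta$ maps the sector of radius $R\ge c\ell$ over $I'$ to a convex set within distance $CR/\ell$ of the origin. By \eqref{eq:count}, the sector contains $\frac12\kappa_\cc R^2|I'|+O((R/\ell)^{2-\delta})$ points of $V_\cc$. Partial summation gives the stated formula for $\sum|I(w,J)|$, taken over the $w$ with $c\ell\le|w|\le T$ and direction in $I$.

The two sums differ only in terms for which the direction of $w$ is within $|w|^{-2}$ of an endpoint of $I$. By \eqref{eq:sep}, there are $O(1)$ such vectors in each dyadic range of lengths. They contribute $O(|J|\ell^{-2})=O(|I|\,|J|)$. The proof for a fixed arc is the same.
\end{proof}

Let $\theta$ be uniform in a fixed arc. Let $n(\cc,A)$ be the number of excursions $w\in V_\cc$ with $|w|\le T$ and $\tau(w)\in[1/A,2/A]$. By Lemma~\ref{lem:count}, its mean is $\kappa_\cc(N+O(1))/A$. Applying the lemma twice, its second factorial moment is at most $\kappa_\cc^2(N^2+O(N))/A^2$. Chebyshev's inequality gives
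\begin{equation}\label{eq:cheb}
\mathbb P\Big(n(\cc,A)<\frac{\kappa_\cc N}{2A}\Big)\le C\frac AN.
\end{equation}
The vectors $w_k$ with $k\le K$ satisfy $|w_k|\le3T$. Conversely, each excursion with $|w|\le T$ and $|\tau(w)|<1/2$ is a $w_k$ with $k\le K$.

\begin{proof}[Proof of Proposition~\ref{prop:stat}(a)]
Consider the excursions with $|w|\le3T$ and $|\tau(w)|\le1/10$. The remaining steps have $a_k\le40$, and there are at most $2N+1$ of them. Sum Lemma~\ref{lem:count} over dyadic intervals $J$ and use Markov's inequality. Outside a set of measure $O(N^{-c})$, the following hold.
\begin{itemize}
\item All these excursions have $1/|\tau|\le N^2$. The expected number of exceptions is $O(1/N)$.
\item $\sum\min(1/|\tau|,N^{2/3})^2\le N^{1.68}$. The mean of this sum is $O(N^{5/3})$.
\item For the excursions with $1/|\tau|\ge N^{0.65}$, the numbers $\log|w|$ are at distance at least $N^{0.1}$ from each other, from $0$ and from $N$. The expected number of violations is $O(N^{0.35}N^{0.1-0.65})$.
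\item $n(\cc,N^{1-3\eps/4})\ge cN^{3\eps/4}$ for every cusp, by \eqref{eq:cheb}.
\end{itemize}
The first property gives $a_k\le4N^2$ for $k\le K$. So $K\ge N/(3\log N)$, and a distance $N^{0.1}$ in $\log|w|$ corresponds to at least $K^{1/20}$ steps. For large $N$, the other three properties give (G1), (G2) and (G3).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:stat}(b)]
Let $\mathcal K\subset\SL_2(\R)/\Lambda$ be the set of $g\Lambda$ for which $gV$ misses the square $(-1,1)^2$. It is compact and has positive Haar measure. The first return map $\mathcal R$ of $g_2$ to $\mathcal K$ is ergodic, by Moore's theorem.

The constructions of Section~\ref{sec:covers}, Proposition~\ref{prop:twist} and Lemma~\ref{lem:dec} apply with $r_\theta$ replaced by almost any $g$ with $g\Lambda\in\mathcal K$, and with $h_0=\xi\circ\psi_0+\mathrm{const}$. Take the $B_k$ in a fixed bounded Borel set of representatives of $\mathcal K$. Any other bounded choice changes each $h_k$ by $O(1)$, which does not affect the limits below.

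For $u\in W^\perp$, let $\vartheta_K(g)=\|u\cdot(h_0-h_K)\|_2^2$. Since $\beta_k(u)=|u|$, Lemma~\ref{lem:dec}(b) gives
\[
0\le\vartheta_K\le CK|u|^2,\qquad|\vartheta_{K+K'}-\vartheta_K-\vartheta_{K'}\circ\mathcal R^K|\le C|u|^2.
\]
By Kingman's theorem, $\vartheta_K/K$ converges almost everywhere to a constant. By Birkhoff's theorem and Kac's lemma, $K/\log\ell_K$ converges almost everywhere to a positive constant.

By Fubini's theorem, for almost every $\theta$ both limits hold at $g=br_\theta$ for some lower triangular $b$ near the identity. The matrices $g_\ell bg_\ell^{-1}$, $\ell\ge1$, are bounded. So each thick scale of $r_\theta$ is within a bounded ratio of a thick scale of $g$, and conversely. The corresponding functions $h_k$ differ by $O(1)$. This gives $K\asymp N$ and the convergence of $\Theta_K/N$. The limit is positive definite on $W^\perp$ by part (a) and Proposition~\ref{prop:llt}.
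\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:stat}(c)]
We have $\hat b_\cc(u)=1+O(|u|^2)$, and $\sum_{\tau\in\cP_\cc}\tau^{-2}<\infty$ almost surely. So the product defining $\hat p_\cP$ converges locally uniformly to a characteristic function. For each $u$ with $u_W\ne0$, some cusp has a drift with $|u\cdot v_i|\ge c|u_W|$. For that cusp,
\begin{equation}\label{eq:factor}
|\hat b_\cc(u/\tau)|\le1-c\qquad\text{whenever }0<|\tau|\le4|u_W|.
\end{equation}
The law of large numbers for $\cP_\cc$ now shows that $\hat p_\cP$ decays exponentially.

Next consider, for each cusp, the point process $\{N\tau_k:k<K,\ \cc_k=\cc\}$. Fix cusps $\cc^1,\dots,\cc^n$ and short compact intervals $J_1,\dots,J_n\subset\R\setminus\{0\}$. Apply Lemma~\ref{lem:count} $n$ times, with partial summation. The expected number of tuples of excursions $w^i\in V_{\cc^i}$ with $|w^1|<\dots<|w^n|\le T$ and $N\tau(w^i)\in J_i$ is
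\[
\Big(\frac{N^n}{n!}+O(N^{n-1}\log N)\Big)\prod_{i=1}^n\frac{\kappa_{\cc^i}|J_i|}N.
\]
Summing over orderings, the factorial moments converge to those of $\cP$. The step $k=K$ has $|N\tau_K|\le R$ with probability tending to zero, by the proof of (a). So the point processes converge jointly to $\cP$ on $\R\setminus\{0\}$.

By Lemma~\ref{lem:count}, a point with $|N\tau_k|<1/R$ occurs with probability $O(1/R)$. The sum of $(N\tau_k)^{-2}$ over the points with $|N\tau_k|>R$ has mean $O(1/R+1/N)$. Together with (b), this shows that the Fourier transform
\[
\hat p_{\theta,T}(D_T^{-1}u)=\exp\Big(-\frac{\Theta_K(u)}{2N}-\frac{K|u_W|^2}{2N^2}\Big)\prod_{\text{cusp steps }k<K}\hat b_{\cc_k}\Big(\frac u{N\tau_k}\Big)
\]
of $\tilde p_{\theta,T}$ converges in distribution to $\hat p_\cP$, for the topology of locally uniform convergence.

It remains to dominate it. By \eqref{eq:cheb}, outside a set of probability $O(1/R)$ we have $n(\cc,A)\ge cN/A$ for all cusps and all dyadic $A\in[16,N/R]$. For $R\le|u_W|\le N^{2/3}$, take the largest dyadic $A\le N/|u_W|$. By \eqref{eq:factor}, the product is $O(e^{-c|u_W|})$. For $|u_W|>N^{2/3}$, the Gaussian factor in $u_W$ is at most $\exp(-c|u_W|^{1/2})$, because $K\asymp N$. The variable $u_\perp$ is controlled by (b).

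So, with probability $1-O(1/R)-o(1)$, the Fourier transform is bounded by $C_R\exp(-c|u|^{1/2})$ for all $u$. It therefore converges in distribution in $L^1(\R^d)$, and Fourier inversion finishes the proof.
\end{proof}

\end{document}
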